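\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathrm{P}}
\newcommand{\np}{\mathrm{NP}}
\newcommand{\conp}{\mathrm{coNP}}
\newcommand{\ph}{\mathrm{PH}}
\newcommand{\am}{\mathrm{AM}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sat}{\mathrm{SAT}}
\newcommand{\few}{\mathrm{NOTFEW}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sigmak}{\Sigma_k^p}

\title{Instance Compression Collapses\\ the Polynomial Hierarchy to NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If two queries to a level of the polynomial hierarchy can be replaced by one,
then the hierarchy collapses to that level. This is known for every level but
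the first. We prove a collapse to the first level when the replacement saves
\emph{length}: if the OR, the AND, or the parity of $t=\poly(s)$ instances of an
NP-hard set, each of length at most $s$, can be compressed to one question of
$O(t\log s)$ bits, then $\np=\conp$. The theorems of Fortnow and Santhanam, Dell
and van Melkebeek, and Drucker conclude only $\conp\subseteq\np/\poly$. It follows
that every kernelization lower bound obtained by deterministic OR- or
AND-cross-composition holds under the assumption $\np\neq\conp$. Bounded-error
compression implies $\conp\subseteq\am$. Relativizing techniques cannot
strengthen the main conclusion to $\p=\np$.
\end{abstract}

\section{Introduction}

Suppose that several questions to NP could always be traded for a single one. How
far would the polynomial hierarchy fall? The strongest answers to questions of
this kind are the \emph{downward} collapses, in which an assumption about access
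to a class forces a collapse of the class itself. The basic example is the
following.

\begin{theorem}[\cite{HHH98} for $k>2$, \cite{BF99} for $k=2$]\label{t:hhh}
Let $k>1$. If $\p^{\sigmak[1]}=\p^{\sigmak[2]}$, then $\sigmak=\Pi_k^p=\ph$.
\end{theorem}

Hemaspaandra, Hemaspaandra, and Hempel~\cite{HHH99} extended this to $m$ versus
$m+1$ queries, again for all $k>1$. The level of greatest interest, $k=1$, is the
one left out. There Kadin's easy-hard technique~\cite{Kad88} gives
$\conp\subseteq\np/\poly$, and Buhrman and Fortnow~\cite{BF99} built an oracle
relative to which $\p^{\np[1]}=\p^{\np[2]}$ and yet $\np\neq\conp$. Recent work
has clarified the \emph{upward} consequences at this level. The two-queries
hypothesis is reported to give $\ph=\p^{\np[1]}$~\cite{Two26}, while relative to
an oracle a collapse of the boolean hierarchy does not give
$\Sigma_2^p=\Pi_2^p$~\cite{Mah26}.

There is a second way to limit access to NP, namely to bound the length of the
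question. The OR of $t$ satisfiability questions is already a single
satisfiability question, but a long one. Can it be made short? This is the
instance compression problem of Harnik and Naor~\cite{HN10} and the distillation
problem of Bodlaender, Downey, Fellows, and Hermelin~\cite{BDFH09}, and the theory
of kernelization lower bounds is built on it. Here too the known consequence is
$\conp\subseteq\np/\poly$. In this paper we remove the advice and obtain
$\np=\conp$.

We need a few definitions in order to state the earlier results and ours. The
alphabet is $\Sigma=\{0,1\}$, logarithms are to base 2, and $L(x)$ is 1 if
$x\in L$ and 0 otherwise. Hardness refers to polynomial-time many-one reductions.
$\sat$ is the set of satisfiable boolean circuits, and the size of a circuit is
the length of its encoding.

\begin{definition}\label{d:comp}
Let $L$ be a set, let $g:\Sigma^*\to\{0,1\}$ be polynomial-time computable, and let
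$t$ be a polynomial whose values are positive integers.
\begin{enumerate}
\item A \emph{$g$-compressor} for $L$, of arity $t$ and cost $m$, is a
polynomial-time machine $F$ for which there is a set $B$, of arbitrary complexity,
with the following property. On input $(1^s,x_1,\dots,x_{t(s)})$, where $s\geq2$
and all $|x_i|\leq s$, $F$ outputs a string $z$ with $|z|\leq m(s)$ and
\[ B(z)=g\bigl(L(x_1)\cdots L(x_{t(s)})\bigr). \tag{$*$} \]
\item In an \emph{errorless nondeterministic} compressor, paths may halt without
output. Some path must give an output, and every output must have length at most
$m(s)$ and satisfy $(*)$. Deterministic and zero-error probabilistic compressors
are special cases.
\item A \emph{bounded-error} compressor is probabilistic. It always outputs at
most $m(s)$ bits, and $(*)$ holds with probability at least $2/3$.
\item A coordinate is \emph{sensitive} at $a\in\Sigma^*$ if flipping it changes
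$g(a)$. We write $\sigma(s)$ for the largest number of sensitive coordinates at
any $a\in\Sigma^{t(s)}$, and we assume throughout that $\sigma(s)\geq1$. For OR,
AND, and parity, $\sigma(s)=t(s)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:known}
Let $L$ be NP-hard. Each of the following implies $\conp\subseteq\np/\poly$.
\begin{enumerate}
\item {\rm(\cite{FS11,DvM14})} $L$ has a deterministic OR-compressor of cost
$O(t\log t)$.
\item {\rm(\cite{Dru15})} $L$ has a deterministic AND-compressor of cost
$O(t\log t)$.
\item {\rm(\cite{Dru15}, see also \cite{Del16})} $L$ has a bounded-error OR- or
AND-compressor of cost $o(t)$.
\end{enumerate}
\end{theorem}

The inclusion $\conp\subseteq\np/\poly$ collapses the hierarchy to its third
level~\cite{Yap83}, and more precisely to $\mathrm{S}_2^{\np}$~\cite{CCHO05}. To
our knowledge no deeper collapse has been derived from the hypotheses of
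Theorem~\ref{t:known}. We prove the following, for every NP-hard $L$ and every $g$.

\begin{enumerate}
\item If $L$ has an errorless nondeterministic $g$-compressor of cost
$O(\sigma(s)\log s)$, then $\ph=\np$. For $L\in\np$ the converse holds too
(Theorem~\ref{t:main}).
\item If $\sigma(s)\to\infty$ and $L$ has a bounded-error $g$-compressor of cost
$o(\sigma(s))$, then $\ph=\am$ (Theorem~\ref{t:random}).
\end{enumerate}

Two consequences are drawn in Section~\ref{s:concl}. First, the standard
kernelization and sparsification lower bounds need only the assumption
$\np\neq\conp$. Second, Theorem~\ref{t:hhh} does hold for $k=1$ if the one query
that replaces two queries of length $s$ has length at most $(2-\epsilon)s$.
Section~\ref{s:oracles} shows that relativizing techniques can neither raise this
bound to $(2+\epsilon)s$ nor strengthen the conclusion of the main theorem to
$\p=\np$.

The idea of the proof is as follows. The earlier arguments use an advice string,
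and a verifier cannot tell whether the advice is good. Our verifier never needs to
know whether an output lies in $B$. It uses only the fact that two tuples with the
\emph{same} output have the same answer, and it can check such a collision for
itself. By the pigeonhole principle, every long enough list of circuits then
contains one whose status can be inferred from that of the others. For OR, this
lets us prune the self-reduction tree, and the proof is short. For AND, the
inferences lead from satisfiable circuits to satisfiable circuits, which seems
useless for proving unsatisfiability. We use them in a proof by contradiction. We
first certify that the circuit does not have a small positive number of solutions.
If it has many, then almost every hyperplane from an explicit list contains one,
and the inferences single out one hyperplane that certainly does. Repeating this
drives a solution to the origin, where it is seen not to exist.

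Several ingredients have earlier sources. Pruning a self-reduction tree goes back
to Berman~\cite{Ber78}, Fortune~\cite{For79}, and Selman~\cite{Sel79}.
Dell~\cite{Del16} observed that a compressor acts like a selector function of
large arity, and used this to construct advice. Harnik and Naor~\cite{HN10}
connected compression with collision finding, and Drucker~\cite{Dru15} also
studied combining functions other than OR and AND. Chen, Flum, and
M\"uller~\cite{CFM11} used self-reduction to obtain lower bounds from
$\p\neq\np$, but for the restricted kernels that do not increase the parameter.
Our hyperplanes come from the powering construction of~\cite{AGHP92}. The
information-theoretic step in Section~\ref{s:random}, and its use together with
statistical difference, are Drucker's.

\section{Main Result: A Downward Collapse from Compression}

We begin by isolating the one property of compressors that we use. The
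\emph{value} of a circuit is 1 if it is satisfiable and 0 otherwise. Lists may
have repeated entries, which are distinguished by their positions.

\begin{definition}\label{d:scheme}
An \emph{inference scheme} consists of a polynomial $w\geq2$ and a relation
$X\vdash_{s,b}C$. Here $b$ is a bit, $X$ is a list of circuits of size at most
$s$, and $C$ is a circuit of size at most $s$. The relation must be in NP when $s$
is given in unary, and it must have two properties.
\begin{description}
\item[Soundness.] If $X\vdash_{s,b}C$ and every entry of $X$ has value $b$, then
$C$ has value $b$.
\item[Abundance.] For every $s$ there is a bit $b(s)$ such that every list of at
least $w(s)$ circuits of size at most $s$ has an entry $C$ with
$X\vdash_{s,b(s)}C$, where $X$ is the list of the other entries.
\end{description}
\end{definition}

\begin{lemma}\label{l:scheme}
If an NP-hard set $L$ has an errorless nondeterministic $g$-compressor of cost
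$O(\sigma(s)\log s)$, then an inference scheme exists.
\end{lemma}

\begin{proof}
Let $F$ be the compressor, and let $c$ be a positive integer such that its cost is
at most $c\,\sigma(s)\log s$ for all $s\geq2$. Let $f$ reduce $\sat$ to $L$, and
fix $e_0\notin L$ and $e_1\in L$. Choose a polynomial $p$ with
$p(s)\geq\max(2,s,|e_0|,|e_1|)$ such that $|f(C)|\leq p(s)$ whenever $C$ has size
at most $s$. Fix $s$, and abbreviate $p=p(s)$, $t=t(p)$, and $\sigma=\sigma(p)$.

A \emph{$b$-frame} is a pair $(a,I)$, where $a\in\Sigma^t$ and $I$ is a nonempty
set of coordinates such that each $i\in I$ is sensitive at $a$ and has $a_i=b$.
Frames can be recognized in polynomial time. Given a frame and a sequence $J$ of
$|I|$ circuits, let $\tau(J)$ be the following input to $F$, with size parameter
$1^p$. The coordinates in $I$ hold the $f$-images of the circuits of $J$, in
order. Every other coordinate $i$ holds $e_{a_i}$.

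Define $X\vdash_{s,b}C$ to mean that there are a $b$-frame $(a,I)$ and sequences
$J,J'$ of length $|I|$ such that
\begin{itemize}
\item $J'$ consists of entries of $X$,
\item $J$ has $C$ in one place and entries of $X$ in all other places, and
\item some path of $F$ on $\tau(J)$ and some path of $F$ on $\tau(J')$ give the
same output.
\end{itemize}
This relation is in NP.

For soundness, suppose that all entries of $X$ have value $b$ and that $C$ does
not. The membership vector of $\tau(J')$ is then $a$, and that of $\tau(J)$ is $a$
with one sensitive coordinate flipped. So $g$ differs on the two vectors, and by
$(*)$ there is no common output.

For abundance, take an $a$ with $\sigma$ sensitive coordinates. At least half of
them carry the same bit, which we call $b(s)$. Let $I$ be the set of these, and
let $u=|I|\geq\sigma/2$. The number of possible outputs is less than
$2p^{c\sigma}\leq(2p^{2c})^u$. Put $w=w(s)=2tp^{2c}$. A list with at least $w$
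entries has at least
\[ \binom{w}{u}\geq (w/u)^u\geq(2p^{2c})^u \]
sets of $u$ positions. Each such set gives a sequence $J$, and $F$ has an output
on $\tau(J)$. Hence two different sets share an output. Let $C$ be the entry at a
position that belongs to the first set and not to the second.
\end{proof}

Our main result is the following.

\begin{theorem}\label{t:main}
If an NP-hard set has an errorless nondeterministic $g$-compressor of cost
$O(\sigma(s)\log s)$, then $\np=\conp=\ph$. Conversely, if $\np=\conp$, then every
NP set has an errorless nondeterministic $g$-compressor of cost $1$.
\end{theorem}

The converse is immediate: guess each bit $L(x_i)$ together with a certificate,
and output the value of $g$. In view of Lemma~\ref{l:scheme}, the forward
direction follows from the next theorem.

\begin{theorem}\label{t:scheme}
If an inference scheme exists, then $\np=\conp$.
\end{theorem}

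\begin{proof}
We describe an NP machine that accepts exactly the unsatisfiable circuits. Let the
input $C$ have $n$ inputs. For $y\in\Sigma^{\leq n}$, let $C_y$ be $C$ with its
first $|y|$ inputs set to $y$. For a subspace $V$ of $\F_2^n$, given by a basis,
let $C_V$ be the circuit with $\dim V$ inputs that evaluates $C$ on the
corresponding linear combination of the basis vectors. Thus the solutions of $C_V$
correspond bijectively to the solutions of $C$ that lie in $V$. Let $s$ be a bound,
polynomial in the size of $C$, on the sizes of all the $C_y$ and $C_V$. Put
$w=w(s)$.

The machine guesses a bit $b$ and runs Procedure~$b$ below. A path rejects as soon
as one of its verifications fails. We will show that neither procedure ever
accepts a satisfiable circuit, and that Procedure~$b(s)$ accepts $C$ if $C$ is
unsatisfiable.

\medskip\noindent\textbf{Procedure 0.} Start with the set $Y$ that contains only
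the empty string. Repeat the following $n$ times.
\begin{enumerate}
\item Replace $Y$ by $\{y0,\,y1 \mid y\in Y\}$.
\item While $|Y|\geq w$: guess $y\in Y$, verify that
$(C_{y'})_{y'\in Y-\{y\}}\vdash_{s,0}C_y$, and delete $y$ from $Y$.
\end{enumerate}
Accept if and only if no member of $Y$ satisfies $C$.

\medskip
We always have $|Y|<2w$, so the running time is polynomial. By soundness, a
satisfiable $C_y$ is deleted only if another satisfiable $C_{y'}$ remains. So if
$C$ is satisfiable, then $Y$ always contains a prefix of a solution, and no path
accepts. If $C$ is unsatisfiable and $b(s)=0$, then abundance supplies all the
deletions, and the final test is passed.

Procedure~1 needs two lemmas, whose proofs we postpone until the present proof is
finished. A \emph{hyperplane} is a linear subspace of codimension one.

\begin{lemma}\label{l:few}
If an inference scheme exists, then there is a set $\few\in\np$ such that, for all
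circuits $D$ and all $j\geq1$:
\begin{enumerate}
\item if $D$ is unsatisfiable, then $(D,1^j)\in\few$, and
\item if $D$ has exactly $j$ solutions, then $(D,1^j)\notin\few$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:hyper}
Given $d,r\geq1$ in unary, one can compute in polynomial time a list of $N\geq r$
hyperplanes of $\F_2^d$ such that every $T\subseteq\F_2^d$ with $|T|\geq r$ is
disjoint from at most $2N/r$ entries of the list.
\end{lemma}

\noindent\textbf{Procedure 1.} Put $r=5w^2$ and $V_n=\F_2^n$. For
$d=n,n-1,\dots,1$, do the following.
\begin{enumerate}
\item Verify that $(C_{V_d},1^j)\in\few$ for each $j$ with $1\leq j<r$.
\item Identify $V_d$ with $\F_2^d$ by means of its basis. Compute the hyperplanes
$U_1,\dots,U_N$ of $V_d$ given by Lemma~\ref{l:hyper}.
\item Guess an index $i$ and $\lceil N/(2w^2)\rceil$ pairwise disjoint sets of
indices. For each of these sets $K$, verify that
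$(C_{U_j})_{j\in K}\vdash_{s,1}C_{U_i}$.
\item Put $V_{d-1}=U_i$, with a basis written in the coordinates of $\F_2^n$.
\end{enumerate}
Accept if and only if $0^n$ does not satisfy $C$.

\medskip
The running time is polynomial. Note that $s$ was fixed before $r$ and $N$ and does
not depend on them.

Suppose that $C$ is satisfiable, and consider a path on which all verifications
succeed. We claim that every $V_d$ contains a solution of $C$. This holds for
$V_n$. If $V_d$ contains a solution and $d\geq1$, then by step~1 it contains at
least $r$ solutions. By Lemma~\ref{l:hyper}, the number of indices $j$ for which
$C_{U_j}$ is unsatisfiable is at most
\[ \frac{2N}{5w^2}<\frac{N}{2w^2}. \]
So one of the disjoint sets of step~3 contains no such index. By soundness,
$C_{U_i}$ is satisfiable, which proves the claim. In particular $V_0=\{0^n\}$
contains a solution, and the path rejects.

Now suppose that $C$ is unsatisfiable and $b(s)=1$. Step~1 can be passed, by
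Lemma~\ref{l:few}, and so can the final test. It remains to show that the guess in
step~3 can always be made. Call a set $K$ of $w-1$ indices \emph{good for
$i\notin K$} if $(C_{U_j})_{j\in K}\vdash_{s,1}C_{U_i}$. We have $N\geq r\geq w$.
By abundance, each set of $w$ indices can be written as $K\cup\{i\}$ with $K$ good
for $i$. So there is an $i$ that has at least
\[ \frac1N\binom{N}{w}=\frac1w\binom{N-1}{w-1} \]
good sets. That is, at least a $1/w$ fraction of the $(w-1)$-element subsets of the
other indices are good for $i$. Order the other indices at random, and cut from
this order
\[ h=\left\lfloor\frac{N-1}{w-1}\right\rfloor
   \geq\left\lfloor\frac Nw\right\rfloor\geq\frac{N}{2w} \]
disjoint blocks of $w-1$ indices. Each block is uniformly distributed, so the
expected number of good blocks is at least $h/w\geq N/(2w^2)$. Some order
therefore yields at least $\lceil N/(2w^2)\rceil$ disjoint good sets.

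Thus $\overline{\sat}\in\np$.
\end{proof}

We turn to the two postponed lemmas.

\begin{proof}[Proof of Lemma~\ref{l:few}]
Let $D$ have $n$ inputs. A \emph{listing} is a string of length $jn$ that consists
of $j$ solutions of $D$ in strictly increasing order. Listings can be recognized
in polynomial time. For $y\in\Sigma^{\leq jn}$, construct circuits $Q^0_y$ and
$Q^1_y$ such that
\begin{itemize}
\item $Q^0_y$ is satisfiable if and only if some listing begins with $y$, and
\item $Q^1_y$ is satisfiable if and only if some listing does not begin with $y$.
\end{itemize}
Their sizes are at most some $s'$ that is polynomial in $j$ and the size of $D$. If
$D$ has exactly $j$ solutions, then there is exactly one listing $v$, and for both
bits $b$,
\[ Q^b_y\text{ has value }b\iff y\text{ is not a prefix of }v. \tag{$**$} \]

Let $\few$ be the set accepted by the following machine. Guess a bit $b$, start
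with the set $Y$ that contains only the empty string, and repeat the following
$jn$ times.
\begin{enumerate}
\item Replace $Y$ by $\{y0,\,y1 \mid y\in Y\}$.
\item While $|Y|\geq w(s')$: guess $y\in Y$, verify that
$(Q^b_{y'})_{y'\in Y-\{y\}}\vdash_{s',b}Q^b_y$, and delete $y$ from $Y$.
\end{enumerate}
Accept if and only if $Y$ contains no listing.

This machine runs in polynomial time. If $D$ is unsatisfiable, then there are no
listings, and by abundance the machine accepts on some path with $b=b(s')$.
Suppose that $D$ has exactly $j$ solutions. The members of $Y$ have equal length,
so at most one of them is a prefix of $v$. If $y$ is that member, then by $(**)$
all the other $Q^b_{y'}$ have value $b$ and $Q^b_y$ does not. By soundness, $y$
cannot be deleted. Hence $v$ belongs to the final set $Y$ on every path that gets
that far, and no path accepts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:hyper}]
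Let $q=2^\ell$ be the least power of two with $q\geq\max(2,dr^3)$. Construct the
field $\F_q$ by exhaustive search, and identify its additive group with
$\F_2^\ell$. For $x\in\F_2^d$ and $\alpha\in\F_q$, put
$x(\alpha)=\sum_{i=1}^d x_i\alpha^{i-1}$. For $\alpha\in\F_q$ and
$\beta\in\F_2^\ell$, the inner product
\[ \lambda_{\alpha,\beta}(x)=\beta\cdot x(\alpha) \]
is an $\F_2$-linear function of $x$. For each of the $N=q^2$ pairs
$(\alpha,\beta)$, list the kernel of $\lambda_{\alpha,\beta}$ if this function is
nonzero, and list the hyperplane $x_1=0$ otherwise.

We may assume that $|T|=r$. Two distinct members of $T$ agree at no more than
$d-1$ points $\alpha$. So the map $x\mapsto x(\alpha)$ is injective on $T$ for all
but at most an $r^2d/q\leq1/r$ fraction of the $\alpha$. Fix such an $\alpha$ and
some $x^*\in T$. The vectors $x(\alpha)-x^*(\alpha)$, for $x\in T$, span a space
with at least $r$ elements. The function $\lambda_{\alpha,\beta}$ is constant on
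$T$ only if $\beta$ is orthogonal to this space, which holds for at most a $1/r$
fraction of the $\beta$. Thus, for all but a $2/r$ fraction of the pairs,
$\lambda_{\alpha,\beta}$ takes both values on $T$. For each such pair the function
is nonzero and its kernel meets $T$.
\end{proof}

\section{A Downward Collapse for Bounded-Error Compression}\label{s:random}

When the compressor can err, a single collision proves nothing. We replace
collisions by closeness of distributions, which Merlin can prove to Arthur.

\begin{theorem}\label{t:random}
Suppose that $\sigma(s)\to\infty$. If an NP-hard set has a bounded-error
$g$-compressor of cost $o(\sigma(s))$, then $\conp\subseteq\am$ and so $\ph=\am$.
\end{theorem}

\begin{proof}
We use three known results.
\begin{enumerate}
\item[(A)] \cite{VV86} A probabilistic polynomial-time procedure maps a circuit
$C$ to a list of circuits. If $C$ is unsatisfiable, then so are all of them. If
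$C$ is satisfiable, then with probability at least $9/10$ one of them has exactly
one solution.
\item[(B)] There is an AM protocol whose input is a pair of sampling circuits,
which accepts with high probability if their distributions have statistical
distance at most $1/20$, and rejects with high probability if the distance is at
least $1/4$. Indeed, since $(1/4)^2>1/20$, this promise problem has a statistical
zero-knowledge proof~\cite{SV03}, and such problems are in
$\am\cap\mathrm{coAM}$~\cite{For89,AH91}.
\item[(C)] Public-coin protocols with a constant number of rounds define only AM
sets~\cite{Bab85}, and $\conp\subseteq\am$ implies $\ph=\am$~\cite{BHZ87}.
\end{enumerate}

Let $F$ be the compressor and $m$ its cost. Given a circuit $D$, form the circuits
$Q^b_y$ from the proof of Lemma~\ref{l:few}, with $j=1$. Let $s$ bound their sizes.
Define $p$, $t$, $\sigma$, frames, and $\tau$ as in the proof of
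Lemma~\ref{l:scheme}. By taking $s$ to be at least a suitable constant, we can
ensure that $m(p)+1\leq\sigma/400$. Let $w$ be the least power of two with
$w\geq100t$.

Consider a $b$-frame $(a,I)$ with $|I|=u$, and a set $W$ of $w$ strings of equal
length. Choose $\eta_1,\dots,\eta_u$ independently and uniformly from $W$, and let
$Z$ be the output of $F$ on $\tau(Q^b_{\eta_1},\dots,Q^b_{\eta_u})$. Let $Z_{i,y}$
be $Z$ conditioned on $\eta_i=y$. Sampling circuits for $Z$ and $Z_{i,y}$ can be
built in polynomial time.

\medskip\noindent\textbf{Fact 1.} \emph{If $u\geq\sigma/2$, then there are $i$ and
$y\in W$ such that $Z$ and $Z_{i,y}$ have distance at most $1/20$.}

\smallskip
Since the $\eta_i$ are independent, their mutual informations with $Z$ satisfy
\[ \sum_{i=1}^u\mathrm{I}(\eta_i;Z)\leq\mathrm{H}(Z)\leq m(p)+1\leq u/200. \]
So $\mathrm{I}(\eta_i;Z)\leq1/200$ for some $i$. This quantity is the average over
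$y$ of the relative entropy of $Z_{i,y}$ with respect to $Z$. Hence for some $y$
that relative entropy is at most $1/200$ bits. By Pinsker's inequality, the
distance is at most $\sqrt{(\ln2)/400}<1/20$.

\medskip\noindent\textbf{Fact 2.} \emph{If $D$ has exactly one solution and
$y\in W$ is a prefix of it, then for every frame and every $i$ the distance between
$Z$ and $Z_{i,y}$ is at least $1/4$.}

\smallskip
By $(**)$, $Q^b_y$ is the only circuit indexed by $W$ whose value is not $b$. With
probability at least $1-u/w\geq0.99$, none of $\eta_1,\dots,\eta_u$ equals $y$, and
then the membership vector is $a$. So $\Pr[B(Z)=g(a)]\geq0.66$. Given $\eta_i=y$,
with probability at least $0.99$ no other sample equals $y$, and then the
membership vector is $a$ with one sensitive coordinate flipped. So
$\Pr[B(Z_{i,y})=g(a)]\leq0.34$. This proves the fact.

\medskip
Here is the protocol for the unsatisfiability of $C$. Arthur applies (A), using
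public coins. For each resulting circuit $D$, Merlin sends a bit $b$, a $b$-frame,
and the record of a run of the pruning loop of Lemma~\ref{l:few} with threshold
$w$. In place of an inference, each deletion of a string $y$ comes with a set
$W\subseteq Y$ of size $w$ that contains $y$, an index $i$, and the claim that $Z$
and $Z_{i,y}$ are close. Arthur checks the frames and the records, and checks that
no final set $Y$ contains a solution of its circuit. Then the two run (B) on all
the claims in parallel, amplified so that the errors sum to at most $1/10$.

If $C$ is unsatisfiable, Merlin chooses frames with $u\geq\sigma/2$ and uses
Fact~1 for every deletion. Arthur then accepts with probability at least $9/10$.
If $C$ is satisfiable, then with probability at least $9/10$ some $D$ has exactly
one solution. To pass Arthur's checks, Merlin must delete a prefix of that
solution. By Fact~2 the accompanying claim concerns distributions at distance at
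least $1/4$. So Arthur accepts with probability at most $1/5$. Now apply (C).
\end{proof}

\section{Relativized Limits}\label{s:oracles}

The proofs above relativize, when circuits are allowed oracle gates. We use the
usual encoding, under which a circuit of size at most $s$ can query only strings
of length at most $s$. Our first oracle shows that relativizing techniques cannot
take the collapse down to P, even for much stronger compression.

\begin{theorem}\label{t:oracle1}
There is an oracle $A$ with $\p^A\neq\np^A$ relative to which the OR, the AND, and
the parity of any number of circuits of size at most $s$ can be compressed, in
deterministic polynomial time, to an $s$-bit instance of a set $B\in\np^A$.
\end{theorem}

\begin{proof}
An \emph{$s$-request} consists of one of the three functions and a tuple of oracle
circuits of size at most $s$. Its \emph{answer} is that function of the values of
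the circuits. For $s\geq2$, \emph{level $s$} consists of the following strings,
encoded so that they are all distinct and longer than $s$:
\begin{itemize}
\item $2^s$ \emph{test strings};
\item for each $z\in\Sigma^s$, $2^s$ \emph{labels} of $z$;
\item for each $s$-request, $s$ strings whose membership bits spell its
\emph{name}, a string in $\Sigma^s$.
\end{itemize}
Strings in no level are left out of $A$. The compressor outputs the name of the
request, and $B$ is the set of strings that have a label in $A$. The answer to an
$s$-request depends only on the levels below $s$.

Suppose that the levels below $s$ are fixed. Suppose also that some $s$-requests
have been promised distinct names other than $0^s$ and $1^s$, and that fewer than
$2^s$ labels have been forbidden. We \emph{complete} level $s$ as follows. Each
remaining request receives the name $1^s$ if its answer is 1, and $0^s$ otherwise.
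We put into $A$ one unforbidden label of $1^s$, and one unforbidden label of each
promised name whose request has answer 1. The compressor is then correct on all
$s$-requests. No test string is put into $A$ unless we say so.

Let $M_1,M_2,\dots$ enumerate the deterministic polynomial-time oracle machines,
where $M_e$ runs in time $n^e+e$. At stage $e$, choose $n$ above all completed
levels with $n^e+e<2^n-2$, and complete the levels below $n$. Simulate $M_e$ on
$1^n$. Queries in levels $s\geq n$ are handled as follows. Test strings and labels
are answered ``no'' and forbidden. When the name of a request is first queried,
the request is promised an unused name other than $0^s$ and $1^s$, and all queries
about it are answered accordingly. If $M_e$ rejects, put an unforbidden test string
of level $n$ into $A$. Then complete the levels $n,\dots,n^e+e$ in order.

All simulated answers agree with $A$. So no $M_e$ decides the $\np^A$ set of those
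$1^n$ for which $A$ contains a test string of level $n$.
\end{proof}

The second oracle is essentially that of Buhrman and Fortnow~\cite{BF99}. What we
add is an accounting of lengths.

\begin{theorem}\label{t:oracle2}
There is an oracle $A$ with $\np^A\neq\conp^A$ relative to which both of the
following hold.
\begin{enumerate}
\item For some $\np^A$-complete set $L$, a polynomial-time machine computes
$L(y)\oplus L(z)$ with one query to $L$, of length $|y|+|z|+O(\log(|y|+2))$.
\item A polynomial-time machine can compute the values of all circuits of size at
most $s$ after receiving $O(s)$ bits that depend only on $s$.
\end{enumerate}
\end{theorem}

\begin{proof}
The \emph{tower numbers} are $1,2,4,16,\dots$, each being 2 raised to the previous
one. Let $A$ be the marked union of a PSPACE-complete set $H$ and a set $S$ that
has at most one string of each tower length and no other strings. We choose $S$ by
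the diagonalization of~\cite{BGS75}. For each nondeterministic polynomial-time
machine in turn, take a fresh, sufficiently large tower number $n$. If the machine
accepts $1^n$ while $S$ has no string of length $n$, add a string of length $n$
that one accepting path does not query. Then
$\{1^n\mid S\cap\Sigma^n=\emptyset\}\in\conp^A-\np^A$.

The set $S\cap\Sigma^{\leq s}$ can be described in $O(s)$ bits. Given this
description, the value of a circuit of size at most $s$ is a PSPACE question, which
$H$ answers. This proves part~2.

For part~1, use a pairing function with
$|\langle y,z\rangle|=|y|+|z|+O(\log(|y|+2))$. For a set $T$, define $v_T(x)$ by
recursion on $|x|$. Let $v_T(0C)$ be the value of the circuit $C$ when $T$ is used
in place of $S$. For $x=1\langle y,z\rangle$, let $h$ be the largest tower number
with $h\leq|x|$, let $T'=T\cap\Sigma^{<h}$, and put
\[ v_T(x)=v_T(y)\oplus v_T(z)\oplus v_{T'}(y)\oplus v_{T'}(z). \]
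Put $v_T(x)=0$ for all other $x$. Then $v_T(x)$ depends only on
$T\cap\Sigma^{\leq|x|}$, and it is computable in polynomial space from $x$ and a
list of that set. Let $L=\{x\mid v_S(x)=1\}$, which is $\np^A$-hard.

Strings $0C$ in $L$ have the usual certificates. Let $x=1\langle y,z\rangle$. The
strings of $S'=S\cap\Sigma^{<h}$ have length at most $\log|x|$, so they can be
found in polynomial time. If $S$ has no string of length $h$, then $v_S(x)=0$.
Otherwise a nondeterministic machine can guess and check that string, and then
compute $v_S(x)$ using $H$. So $L\in\np^A$. Finally,
\[ L(y)\oplus L(z)=L(x)\oplus v_{S'}(y)\oplus v_{S'}(z), \]
and the last two terms can be computed using $H$.
\end{proof}

Dell and van Melkebeek~\cite{DvM14} proved part~1 of Theorem~\ref{t:known} even for
protocols in which the compressing machine converses with an all-powerful party
that has no input. Our theorems do not cover such protocols. Part~2 of
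Theorem~\ref{t:oracle2} shows that no relativizing proof can derive $\np=\conp$
from them.

\section{Conclusions}\label{s:concl}

We have shown that errorless compression of NP questions collapses the polynomial
hierarchy to NP, and that bounded-error compression collapses it to AM. We close
with the two consequences announced in the introduction.

The first concerns kernelization. Following~\cite{BJK14}, a \emph{polynomial
equivalence relation} is a polynomial-time decidable equivalence relation that
divides $\Sigma^{\leq s}$ into $s^{O(1)}$ classes. An OR- (respectively AND-)
\emph{cross-composition} of $L$ into a parameterized problem $Q$ is a deterministic
polynomial-time map that takes $t$ equivalent strings of length at most $s$ to a
pair $(y,k)$. The pair must be in $Q$ if and only if some (respectively all) of the
strings are in $L$. A \emph{compression} of $Q$ is a polynomial-time many-one
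reduction from $Q$ to an arbitrary set. Kernels are a special case.

\begin{corollary}\label{c:kernel}
Assume $\np\neq\conp$. Let $d\geq1$ and $\epsilon>0$. If an NP-hard set OR- or
AND-cross-composes into $Q$ with $k\leq t^{1/d+o(1)}s^{O(1)}$, then $Q$ has no
compression to $O(k^{d-\epsilon})$ bits. In particular, if
$k\leq(s+\log t)^{O(1)}$, then $Q$ has no polynomial kernel.
\end{corollary}

\begin{proof}
Suppose that there is such a compression, where without loss of generality
$\epsilon<d$. Given $t$ strings of length at most $s$, sort them into equivalence
classes, compose each class, compress each result, and output the list of the
compressed strings. This list determines the OR (respectively the AND) of the
inputs. Its length is $O(t^{1-\delta}s^e)$ for some constants $\delta>0$ and
$e\geq1$. With $t(s)=s^{\lceil e/\delta\rceil}$ we have a compressor of cost
$O(t)$, and Theorem~\ref{t:main} gives $\np=\conp$.
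\end{proof}

Thus the published compositions can be used unchanged. For example, unless
$\np=\conp$:
\begin{itemize}
\item $k$-Path and Treewidth have no polynomial kernels. Here disjoint union is an
OR-composition and an AND-composition, respectively~\cite{BDFH09}.
\item Vertex Cover has no compression to $O(k^{2-\epsilon})$ bits, and for
$d\geq3$, $d$-SAT on $n$ variables has no compression to $O(n^{d-\epsilon})$ bits.
Here we use the reductions of~\cite{DvM14}, which map the OR of $t$ 3-CNF formulas
of length $s$ to Vertex Cover on $t^{1/2+o(1)}s^{O(1)}$ vertices and to $d$-SAT on
$t^{1/d+o(1)}s^{O(1)}$ variables.
\end{itemize}

The second consequence concerns the missing case of Theorem~\ref{t:hhh}. For a
$\sigmak$-complete set $L$, the hypothesis $\p^{\sigmak[1]}=\p^{\sigmak[2]}$
provides a machine that computes $L(y)\oplus L(z)$ with one query to $L$. If that
query is shorter than the two original ones together, by a constant factor, then
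the collapse goes all the way down, for every $k\geq1$.

\begin{corollary}\label{c:two}
Let $L$ be NP-hard and let $0<\epsilon<1$. Suppose that a deterministic
polynomial-time machine computes $L(y)\oplus L(z)$ with one query to $L$, of length
at most $(2-\epsilon)\max(|y|,|z|)+O(1)$. Then $\np=\conp=\ph$.
\end{corollary}

\begin{proof}
Run the machine, with a clock, on both possible answers to its query. This yields
a bit $\beta$ and a string $x$ with $L(y)\oplus L(z)=\beta\oplus L(x)$. Here $x$ is
the query, or is a fixed nonmember of $L$ if the result does not depend on the
answer. Given $t$ strings of length at most $s$, pad the list with that nonmember
until its length is a power of two. Combine the strings in pairs along a balanced
binary tree, adding up the bits $\beta$ modulo 2. The result is one bit and one
string of length $O((2-\epsilon)^{\log t}s)=O(t^{1-\delta}s)$, where
$\delta=1-\log(2-\epsilon)>0$. Together they determine the parity of the $t$
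membership bits. With $t(s)=s^{\lceil1/\delta\rceil}$ this is a parity-compressor
of cost $O(t)$, and Theorem~\ref{t:main} applies.
\end{proof}

By part~1 of Theorem~\ref{t:oracle2}, the constant 2 in Corollary~\ref{c:two} is
the exact limit of relativizing techniques. Whether $\p^{\np[1]}=\p^{\np[2]}$
implies $\np=\conp$ with no restriction on length remains open.

{\small
\begin{thebibliography}{CCHO05}

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures and Algorithms}, 3(3), 1992.

\bibitem[AH91]{AH91} W.~Aiello and J.~H{\aa}stad. Statistical zero-knowledge
languages can be recognized in two rounds. \emph{J. Comput. Syst. Sci.}, 42(3), 1991.

\bibitem[Bab85]{Bab85} L.~Babai. Trading group theory for randomness. In
\emph{Proc. 17th STOC}, 1985.

\bibitem[BDFH09]{BDFH09} H.~Bodlaender, R.~Downey, M.~Fellows, and D.~Hermelin.
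On problems without polynomial kernels. \emph{J. Comput. Syst. Sci.}, 75(8), 2009.

\bibitem[Ber78]{Ber78} P.~Berman. Relationship between density and deterministic
complexity of NP-complete languages. In \emph{Proc. 5th ICALP}, 1978.

\bibitem[BF99]{BF99} H.~Buhrman and L.~Fortnow. Two queries.
\emph{J. Comput. Syst. Sci.}, 59(2), 1999.

\bibitem[BGS75]{BGS75} T.~Baker, J.~Gill, and R.~Solovay. Relativizations of the
P=?NP question. \emph{SIAM J. Comput.}, 4(4), 1975.

\bibitem[BHZ87]{BHZ87} R.~Boppana, J.~H{\aa}stad, and S.~Zachos. Does co-NP have
short interactive proofs? \emph{Inform. Process. Lett.}, 25(2), 1987.

\bibitem[BJK14]{BJK14} H.~Bodlaender, B.~Jansen, and S.~Kratsch. Kernelization
lower bounds by cross-composition. \emph{SIAM J. Discrete Math.}, 28(1), 2014.

\bibitem[CCHO05]{CCHO05} J.~Cai, V.~Chakaravarthy, L.~Hemaspaandra, and M.~Ogihara.
Competing provers yield improved Karp--Lipton collapse results.
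\emph{Inform. and Comput.}, 198(1), 2005.

\bibitem[CFM11]{CFM11} Y.~Chen, J.~Flum, and M.~M\"uller. Lower bounds for
kernelizations and other preprocessing procedures. \emph{Theory Comput. Syst.},
48(4), 2011.

\bibitem[Del16]{Del16} H.~Dell. AND-compression of NP-complete problems:
Streamlined proof and minor observations. \emph{Algorithmica}, 75(2), 2016.

\bibitem[Dru15]{Dru15} A.~Drucker. New limits to classical and quantum instance
compression. \emph{SIAM J. Comput.}, 44(5), 2015.

\bibitem[DvM14]{DvM14} H.~Dell and D.~van Melkebeek. Satisfiability allows no
nontrivial sparsification unless the polynomial-time hierarchy collapses.
\emph{J. ACM}, 61(4), 2014.

\bibitem[For79]{For79} S.~Fortune. A note on sparse complete sets.
\emph{SIAM J. Comput.}, 8(3), 1979.

\bibitem[For89]{For89} L.~Fortnow. The complexity of perfect zero-knowledge.
\emph{Advances in Computing Research}, 5, 1989.

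\bibitem[FS11]{FS11} L.~Fortnow and R.~Santhanam. Infeasibility of instance
compression and succinct PCPs for NP. \emph{J. Comput. Syst. Sci.}, 77(1), 2011.

\bibitem[HHH98]{HHH98} E.~Hemaspaandra, L.~Hemaspaandra, and H.~Hempel. A downward
collapse within the polynomial hierarchy. \emph{SIAM J. Comput.}, 28(2), 1998.

\bibitem[HHH99]{HHH99} E.~Hemaspaandra, L.~Hemaspaandra, and H.~Hempel.
Translating equality downwards. arXiv preprint, October 1999.

\bibitem[HN10]{HN10} D.~Harnik and M.~Naor. On the compressibility of NP instances
and cryptographic applications. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem[Kad88]{Kad88} J.~Kadin. The polynomial time hierarchy collapses if the
boolean hierarchy collapses. \emph{SIAM J. Comput.}, 17(6), 1988. Erratum in 20(2).

\bibitem[Mah26]{Mah26} M.~A. Mahmoud. An oracle relative to which the Boolean
hierarchy collapses to its second level and $\Sigma_2^p\neq\Pi_2^p$.
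arXiv:2612.31912, 2026.

\bibitem[Sel79]{Sel79} A.~Selman. P-selective sets, tally languages, and the
behavior of polynomial time reducibilities on NP. \emph{Math. Systems Theory},
13, 1979.

\bibitem[SV03]{SV03} A.~Sahai and S.~Vadhan. A complete problem for statistical
zero knowledge. \emph{J. ACM}, 50(2), 2003.

\bibitem[Two26]{Two26} If two queries equal one, the polynomial hierarchy collapses
to one query. Manuscript, \texttt{github.com/fortnow/AI-Papers}; as reported
in~\cite{Mah26}.

\bibitem[VV86]{VV86} L.~Valiant and V.~Vazirani. NP is as easy as detecting unique
solutions. \emph{Theoret. Comput. Sci.}, 47, 1986.

\bibitem[Yap83]{Yap83} C.~Yap. Some consequences of non-uniform conditions on
uniform classes. \emph{Theoret. Comput. Sci.}, 26, 1983.

\end{thebibliography}
}

\end{document}
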